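\documentclass{article}
\usepackage[letterpaper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}

\begin{document}
\title{Limits on Quantum Communication for Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two parties hold convex Lipschitz functions on the unit $\ell_p$ ball of $\R^d$ and want to minimize their sum to accuracy $\eps$. They can do so by exchanging $O(d\log(1/\eps))$ subgradients, each compressed to $O(d\log d)$ bits. We ask: Can they do substantially better with qubits, prior entanglement and unlimited interaction? We show that at high accuracy they cannot. Every protocol exchanges
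\[
\Omega\bigl(d\log(1/\eps)\cdot\min\{d,\ \log(1/\eps)/\log d\}\bigr)
\]
qubits. For $\eps\le d^{-d}$ this is $\Omega(d^2\log(1/\eps))$, which determines the quantum complexity of the problem of Tsitsiklis and Luo up to a factor $O(\log d)$, for every $p$. The cost is $d$ times the number of bits needed to write down the answer.
\end{abstract}

\section{Introduction}

We study how much communication is needed to minimize a convex function. Mayekar and Tyagi~\cite{MT} determined, up to logarithmic factors, how many bits of each stochastic gradient must be kept to preserve the $1/\sqrt T$ rate over $\ell_p$ spaces. Their answer ranges from about $d$ for $p\le2$ to $\log d$ for $p=\infty$. Their lower bounds concern memoryless quantizers that see one noisy gradient at a time. A limit on compression in general should also cover parties that know their functions exactly, remember the past, and send whatever they like, including quantum states.

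The classical form of this question is due to Tsitsiklis and Luo~\cite{TL}. Alice holds a convex function $f_1$, Bob holds a convex function $f_2$, and they seek an $\eps$-minimizer of $f_1+f_2$. Tsitsiklis and Luo proved that $\Omega(d\log(1/\eps))$ bits are necessary, and gave a protocol whose cost is quadratic in $d$ up to logarithmic factors. The protocol of Vempala, Wang and Woodruff~\cite[Theorem~1.12]{VWW} for convex programs uses $O(d^2\log d\,\log(d/\eps))$ bits.

We show that for $\eps\le d^{-d}$ this upper bound is optimal up to its $\log d$ factor, even among quantum protocols with unlimited entanglement and any number of rounds.

Our hard instances have two ingredients. The first is a matrix that can be reached only through the product of a matrix of Bob's and a matrix of Alice's. The product nearly vanishes, so even a coarse matrix-vector multiplication costs about $d\log(1/\eps)$ qubits. The second is a sequence of random tables, built into Bob's function at successively finer scales. The result of one multiplication selects a table entry, and that entry is the vector for the next multiplication. The minimizer reveals the end of this chain.

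The main step is to show that the costs of these multiplications add up. This does not follow from the length of the answer, or from the cost of verifying it: for our instances, a minimizer and the two gradients there form a certificate of only $O(d\log(1/\eps))$ bits. We instead follow the protocol in time. Until Bob can guess the next address, the table entry at that address is almost independent of Alice's state, and he can replace it by a vector of his choice. If a short stretch of the protocol then advanced the chain, the parties could run it forwards and backwards on many vectors and learn the hidden matrix too cheaply.

We know of no published lower bound that exceeds the length of the answer for unrestricted interactive protocols. Korhonen and Alistarh~\cite{KA} extend the bound of~\cite{TL} to randomized protocols and many machines. Bounds quadratic in $d$ are known for one round~\cite{AS} and for restricted binary gradient oracles~\cite{BKM}. They are also known for exact linear algebra over the integers~\cite{VWW} and over finite fields~\cite{SW}, in the latter case for quantum protocols too. In the other direction, quantum messages give exponential savings for linear regression when the output is a quantum state~\cite{MS}.

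Several ideas in the proof come from earlier work. Nested cubes are a standard device in oracle lower bounds~\cite{NY}. The cost of resolving a tiny inner product was studied by Ghadiri et al.~\cite{Gh}. Low rank of Fourier frequencies underlies the recent quantum query bounds of Childs~\cite{Ch} and Augustino et al.~\cite{Au}. Our treatment of the tables uses the average encoding and local transition arguments of Klauck et al.~\cite{KNTZ}, and is related to the privacy tradeoff of Jain, Radhakrishnan and Sen~\cite{JRS}. Our rewinding step adapts the reductions from quantum advice to multi-instance games of Chung et al.~\cite{CGLQ} and Liu~\cite{Liu}.

\textbf{Notation}: Logarithms are to the base $2$, and $\lambda:=\log(1/\eps)$. We write $|x|$ for the Euclidean norm of a real vector. For a matrix $S$, we write $\norm S$ for the operator norm, $\norm S_F$ for the Frobenius norm, and $\sigma_1(S)\ge\sigma_2(S)\ge\cdots$ for the singular values. All implied constants are absolute.

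\section{Preliminaries}

\subsection{The Setup}

Let $\X$ be the unit $\ell_p$ ball of $\R^d$. Alice receives $f_1$ and Bob receives $f_2$, both convex and $1$-Lipschitz on $\X$ in the $\ell_p$ norm. A point $\hat x\in\X$ is an \emph{$\eps$-minimizer} if $(f_1+f_2)(\hat x)\le\min_\X(f_1+f_2)+\eps$.

\begin{defn}[Quantum protocols]
The parties start with an arbitrary finite-dimensional pure state that does not depend on their inputs. In each step, one party applies a unitary to its own registers and hands one qubit to the other. The order of senders is fixed, and each unitary may depend arbitrarily on the sender's input. At the end Bob performs a measurement, which may depend on his input, and outputs the result. The \emph{cost} is the number of qubits sent.
\end{defn}

Randomness and intermediate measurements can be purified, so we use them freely. The model includes classical randomized protocols, up to a factor $2$ if their order of senders is adaptive.

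We denote by $Q^*(\eps,p)$ the least cost of a quantum protocol that outputs an $\eps$-minimizer with probability at least $2/3$ on every input. We denote by $D^*(\eps,p)$ the least cost of a deterministic classical protocol that always outputs one.

\subsection{Basic Facts about Quantum Protocols}

We use the following standard facts.
\begin{enumerate}
\item[(F1)] For a protocol of cost $C$, the probability of any given output has the form $\sum_{i=1}^{4^C}\ip{\alpha_i}{\beta_i}$. The vectors $\alpha_i,\beta_i$ have norm at most $1$, $\alpha_i$ depends only on Alice's input, and $\beta_i$ only on Bob's~\cite{Kr,LS}. To see this, expand each transmitted qubit in the standard basis. The final state becomes a sum of $2^C$ terms, each obtained from the initial state by a tensor product of two local contractions.

\item[(F2)] Suppose one party has a random classical input $X$, independent of the initial state. After $C$ qubits have been sent, the registers $\mathsf R$ of the other party satisfy $I(X;\mathsf R)\le2C$~\cite{CDNT}. If $X$ has independent components $X_c$, then $\sum_cI(X_c;\mathsf R)\le I(X;\mathsf R)$.

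\item[(F3)] Let $F(\rho,\rho')=\norm{\sqrt\rho\sqrt{\rho'}}_1$. Then $\sqrt{1-F}$ is a metric. Two purifications of $\rho,\rho'$ in the same space can be given inner product $F(\rho,\rho')$ by a unitary on the purifying system (Uhlmann's theorem; see~\cite{Wa}). Also, $D(\rho\|\rho')\ge-2\log F(\rho,\rho')$~\cite{MDSFT}, and hence $1-F(\rho,\rho')\le\frac{\ln2}2D(\rho\|\rho')$.
\end{enumerate}

\section{Main Result: Characterization of $Q^*(\eps,p)$ at High Accuracy}

\begin{thm}\label{t:main}
There are absolute constants $a_0,a_1>0$ such that for all $d\ge2$, $p\in[1,\infty]$ and $0<\eps\le1/10$,
\[
a_0\,d\lambda\,\min\Bigl\{d,\frac{\lambda}{\log d}\Bigr\}\ \le\ Q^*(\eps,p)\ \le\ D^*(\eps,p)\ \le\ a_1\,d^2\lambda\log d .
\]
In particular, for $\eps\le d^{-d}$ both $Q^*(\eps,p)$ and $D^*(\eps,p)$ equal $d^2\log(1/\eps)$ up to a factor $O(\log d)$.
\end{thm}

Our contribution is the lower bound. We recall the protocol behind the upper bound in Section~\ref{s:upper}, construct the hard instances in Section~\ref{s:inst}, and prove the lower bound in Section~\ref{s:lower}. We first record three consequences.

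\begin{rem}[Quantum versus classical]
For $\eps\le d^{-d}$, randomness, quantum messages and entanglement together save at most a factor $O(\log d)$ over a deterministic exchange of quantized subgradients.
\end{rem}

\begin{rem}[Precision per iteration]
With exact subgradients, $\Theta(d\lambda)$ iterations are necessary and sufficient at high accuracy~\cite{NY}. In the spirit of~\cite{MT}, one can ask for the shortest messages that preserve this iteration count. For $\eps\le d^{-d}$, Theorem~\ref{t:main} shows that $\Omega(d)$ qubits per iteration are necessary, and Section~\ref{s:upper} shows that $O(d\log d)$ bits suffice. Neither bound depends on $\eps$ or $p$. Thus the logarithmic precision that suffices for $p=\infty$ at the $1/\sqrt T$ rate does not carry over to the geometric rate.
\end{rem}

\begin{rem}[Intermediate accuracy]
The lower bound exceeds the length $d\lambda$ of the answer by an unbounded factor as soon as $1/\eps$ is superpolynomial in $d$.
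\end{rem}

\section{A Quantizer Attaining the Upper Bound}\label{s:upper}

The protocol is the center of gravity method with quantized cuts, as in~\cite{TL,VWW}. We include its short analysis for completeness. We use two facts about an isotropic convex body in $\R^\ell$: it lies in the ball of radius $\ell+1$~\cite{KLS}, and for every unit vector $g$ the halfspace $\{\ip g\cdot>1/10\}$ contains at least a fraction $1/e-1/10>1/4$ of its volume~\cite[Section~5]{LV}.

Subtracting constants, assume that $f_1(0)=f_2(0)=0$. Put $\ell=d+2$. The parties maintain a convex body $\cK\subset\R^\ell$ known to both, initially $\X\times[-2,2]^2$. In each iteration they compute its centroid $(x,b_1,b_2)$, and party $i$ announces whether $b_i\ge f_i(x)$.
\begin{enumerate}
\item If both inequalities hold, they record the centroid and intersect $\cK$ with the halfspace $\{(x',b_1',b_2'):b_1'+b_2'\le b_1+b_2\}$.
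\item Otherwise, let $i$ be the first party whose inequality fails, and use coordinates in which $\cK$ is isotropic. A subgradient of $f_i$ at $x$ gives a unit vector $g$ with $\ip g\cdot\le0$ on the set $\{b_i'\ge f_i(x')\}$. Party $i$ sends a unit vector $\hat g$ from a fixed net, with $|g-\hat g|\le1/(10(\ell+1))$. This takes $O(d\log d)$ bits. They intersect $\cK$ with $\{\ip{\hat g}\cdot\le1/10\}$.
\end{enumerate}

Each iteration removes at least a quarter of the volume. A cut of the second kind removes no point with $b_i'\ge f_i(x')$.

Let $x^*$ be a minimizer, with value $f^*$. Consider the points with $x'\in x^*+\frac\eps8(\X-x^*)$ and $b_i'\in[f_i(x'),f_i(x')+\eps/4]$ for $i=1,2$. They satisfy $b_1'+b_2'\le f^*+\eps$ and fill at least a fraction $(\eps/16)^\ell$ of the initial body. After $\lceil3\ell(\lambda+4)\rceil$ iterations one of them has been removed, necessarily by a cut of the first kind. The recorded centroid with the least $b_1+b_2$ therefore gives an $\eps$-minimizer. This proves the upper bound in Theorem~\ref{t:main}.

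\section{Our Hard Instances}\label{s:inst}

We set
\begin{gather*}
w=\lfloor d/10001\rfloor,\qquad n=10^4w,\qquad L=\lceil d\lambda\rceil^{100},\qquad\tau=\eps^{1/8},\\
k=\Bigl\lfloor\min\Bigl\{\frac w{1000},\frac\lambda{80\log L}\Bigr\}\Bigr\rfloor .
\end{gather*}
The chain will have length $k$. Until the last paragraph of Section~\ref{s:lower}, we assume that $k\ge1$. Then $w\ge1000$ and $\tau\le L^{-10k}$. We repeatedly use $d\lambda\le L^{1/100}$ to absorb small factors into powers of $L$.

Let $\V=\{1/L,2/L,\dots,1\}^w$. Let $\cG$ be the set of $w\times w$ matrices with columns in $\V$, so that $|\cG|=L^{w^2}$.

\subsection{A matrix that is expensive to learn}

A matrix in $\cG$ is described by $w^2\log L$ bits. We hide it so that learning it costs $w^2\lambda$ qubits.

\begin{lem}\label{l:mask}
There is a finitely supported distribution $\mu$ of triples $(G,A,B)$, with $G\in\cG$, $A\in[-L,L]^{n\times w}$ and $B\in[-L,L]^{w\times n}$, such that the following hold.
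\begin{enumerate}
\item Every triple in the support satisfies $\norm{BA/\tau-G}\le L^{-4}$.
\item If Alice receives $A$ and Bob receives $B$, a quantum protocol of cost at most $w^2\lambda$ outputs $G$ with probability at most $L^{-w^2/5}$.
\end{enumerate}
\end{lem}

\begin{proof}
We show that the output probabilities of a cheap protocol, as functions of $G$, lie close to a space of dimension much smaller than $|\cG|$.

\paragraph{The distribution.}
Let $\gamma$ be the law of $(A,B)$ with independent standard Gaussian entries. Put $\nu=\tau L^{-6}$ and
\[
\kappa_G(A,B)=\exp\Bigl(-\frac{\norm{BA-\tau G}_F^2}{2\nu^2}\Bigr),\qquad\Gamma(G)=\E_\gamma\,\kappa_G .
\]
Under $\mu_0$, the matrix $G$ is uniform on $\cG$, and given $G$ the pair $(A,B)$ has density $\kappa_G/\Gamma(G)$ with respect to $\gamma$.

With $\gamma$-probability at least $1/2$, all singular values of $A$ lie in $[1,n]$. Given such an $A$, the rows of $BA$ are independent with law $N(0,A^\top A)$. On the cube of side $\nu$ centered at $\tau G$, the density of $BA$ is then at least $e^{-1/2}(\sqrt{2\pi}\,n)^{-w^2}$, and $\kappa_G\ge e^{-w^2/8}$. Hence
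\begin{equation}\label{e:Gamma}
\Gamma(G)\ge\bigl(\nu/(10n)\bigr)^{w^2}\ge(\tau L^{-7})^{w^2}.
\end{equation}

Consider the event that all entries of $A$ and $B$ lie in $[-L,L]$ and that $\norm{BA-\tau G}_F\le L\nu$. Under $\mu_0$ it fails with probability at most $(4nw+1)e^{-L^2/2}/\min_G\Gamma(G)\le1/2$. We obtain $\mu$ by conditioning on this event and rounding the entries of $A$ and $B$ towards zero to multiples of $\tau L^{-7}$. Rounding changes $BA$ by at most $2nw\tau L^{-6}$ in Frobenius norm, so the first claim holds.

Each party can round its own matrix, and use a default input if the result is outside the support. It therefore suffices to bound the success probability under $\mu_0$ by $\frac12L^{-w^2/5}$.

\paragraph{Fourier decay.}
Let $\pi_g(A,B)$ be the probability that the protocol outputs $g\in\cG$. For $S\in\R^{w\times w}$, put $\hat\pi_g(S)=\E_\gamma[\pi_g(A,B)\,e^{i\ip S{BA}}]$. Clearly $|\hat\pi_g(S)|\le1$.

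For independent standard Gaussians $a,b$ and $s\ge0$, we have
\[
\bigl|\E[\alpha(a)\beta(b)e^{isab}]\bigr|\le\max\{1,s\}^{-1/2}\bigl(\E|\alpha(a)|^2\,\E|\beta(b)|^2\bigr)^{1/2}.
\]
For $s\le1$ this is the Cauchy--Schwarz inequality. For $s>1$ it follows from Plancherel's theorem, since the Gaussian density is at most $(2\pi)^{-1/2}$.

By the singular value decomposition, $\ip S{BA}=\sum_j\sigma_j(S)\ip{a_j}{b_j}$. Here the $a_j,b_j$ are independent standard Gaussian vectors in $\R^n$, obtained by rotating $A$ and $B$ separately. The kernel $e^{i\ip S{BA}}$ is thus a tensor product of $nw$ scalar kernels. Operator norms multiply under tensor products, and are unchanged on passing to Hilbert space valued functions. Since $4^{w^2\lambda}=\tau^{-16w^2}$, fact (F1) gives
\begin{equation}\label{e:decay}
|\hat\pi_g(S)|\le\tau^{-16w^2}\prod_{j=1}^w\max\{1,\sigma_j(S)\}^{-n/2}.
\end{equation}

\paragraph{A space of small dimension.}
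Let $q_g(G)$ be the probability of output $g$ given $G$, under $\mu_0$. Let $R\in\R^{w\times w}$ have independent $N(0,L^{12})$ entries. Then $\kappa_G(A,B)=\E_R\,e^{i\ip R{BA/\tau-G}}$, so
\begin{equation}\label{e:fourier}
\Gamma(G)\,q_g(G)=\E_R\bigl[\hat\pi_g(R/\tau)\,e^{-i\ip RG}\bigr].
\end{equation}
Put $t=\lfloor w/100\rfloor$. Call $R$ \emph{regular} if its entries lie in $[-L^7,L^7]$ and $\sigma_{t+1}(R)\le\sqrt\tau$. The first condition fails with probability at most $2w^2e^{-L^2/2}\le\tau^{3w^2}$. If the second fails, then~\eqref{e:decay} gives
\[
|\hat\pi_g(R/\tau)|\le\tau^{-16w^2+(t+1)n/4}\le\tau^{9w^2}.
\]
So the matrices that are not regular contribute at most $2\tau^{3w^2}$ to~\eqref{e:fourier}.

For regular $R$, truncate the singular value decomposition to write $R=XY^\top+R'$, with $X,Y\in\R^{w\times t}$ and $\norm{R'}\le\sqrt\tau$. For all $G\in\cG$,
\[
|\ip{XY^\top}G|\le w^2L^7\le L^8,\qquad|\ip{R'}G|\le w^{3/2}\sqrt\tau\le\tau^{1/4}.
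\]
Replace $e^{-i\ip{XY^\top}G}$ by the first $L^9$ terms of its exponential series, and $e^{-i\ip{R'}G}$ by the first $12w^2$ terms. Each error is at most $\tau^{3w^2}$, so the error in the product is at most $3\tau^{3w^2}$.

The first truncated series is a polynomial in the $2tw$ entries of $X$ and $Y$, of degree less than $L^9$ in each. As a function of $G$, it lies in the span of its at most $L^{18tw}$ coefficients, which do not depend on $R$. The second is a polynomial in $G$ of degree less than $12w^2$, and such polynomials form a space of dimension at most $2^{13w^2}$. The products of functions from these two spaces, divided by $\Gamma$, span a space $\mathcal W\subset\mathbb C^{\cG}$ with
\[
\dim\mathcal W\le L^{18tw}\,2^{13w^2}\le L^{w^2/2}.
\]
By~\eqref{e:Gamma} and~\eqref{e:fourier}, each $q_g$ is within $5(\tau^2L^7)^{w^2}\le L^{-2w^2}$ of $\mathcal W$ in the maximum norm. It is therefore within $L^{-w^2}$ of $\mathcal W$ in the Euclidean norm of $\mathbb C^\cG$.

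\paragraph{Counting.}
Let $\Pi$ be the orthogonal projection onto $\mathcal W$, and let $(e_g)$ be the standard basis of $\mathbb C^\cG$. Then $q_g(g)\le\norm{q_g}_2\norm{\Pi e_g}_2+L^{-w^2}$. Moreover, $\sum_g\norm{q_g}_2^2\le\sum_{g,G}q_g(G)\le|\cG|$ and $\sum_g\norm{\Pi e_g}_2^2=\dim\mathcal W$. By the Cauchy--Schwarz inequality, the success probability under $\mu_0$ is
\[
\frac1{|\cG|}\sum_gq_g(g)\le\sqrt{\frac{\dim\mathcal W}{|\cG|}}+L^{-w^2}\le2L^{-w^2/4}\le\tfrac12L^{-w^2/5}.\qedhere
\]
\end{proof}

\subsection{The two functions}\label{s:functions}

Fix $(G,A,B)$ in the support of $\mu$. Our functions depend on $w+n\le d$ coordinates, which we write as $x=(z,y)\in\R^w\times\R^n$.

\paragraph{The quadratic part.}
Put $N=B/(\tau L^3)$ and $M=NA$. Then
\[
\norm N\le\frac1{\tau L},\qquad\norm{L^3M-G}\le L^{-4},\qquad\norm M\le2wL^{-3}.
\]
Bob knows the linear map $Jx=(z,Ny)\in\R^{2w}$. Consider the positive definite quadratic
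\[
f_0(x)=\frac{|y-Az|^2}{2\tau^3}+\frac{|Jx|^2}2 .
\]
For $u\in\R^w$, let $x(u)$ minimize $f_0(x)-\ip uz$, and define the linear map $K$ by $Ku=Jx(u)$.

\begin{lem}\label{l:K}
We have $|Ku|\le|u|$ and $|x(u)|\le L^2|u|$. If $Ku=(z,\omega)$, then $|L^3\omega-Gu|\le2L^{-4}|u|$.
\end{lem}

\begin{proof}
At the minimizer, $\tau^{-3}|y-Az|^2+|Ku|^2=\ip uz\le|u|\,|Ku|$. Hence $|Ku|\le|u|$ and $|y-Az|\le|u|$, so $|x(u)|\le(2+\norm A)|u|\le L^2|u|$.

The stationarity conditions give $y=Az-\tau^3N^\top\omega$ and $z+M^\top\omega=u$. Since $\omega=Ny$, we get $(I+\Delta)\omega=Mu$ with $\Delta=MM^\top+\tau^3NN^\top$. The matrix $\Delta$ is positive semidefinite and $\norm\Delta\le L^{-5}$. Therefore $L^3|\omega-Mu|\le L^{-2}|Mu|\le L^{-4}|u|$, which gives the last claim.
\end{proof}

\paragraph{The chain.}
Put $\eta=L^{-11}$. For $1\le j\le k$, partition $\R^{2w}$ into a grid of half-open cubes of side $s_j=L^{-7}\eta^j$, with a shift to be chosen below. Let $\cC_j$ be the set of those cubes that meet the Euclidean unit ball, and let $m_c$ denote the center of a cube $c$. Let $\cC_0=\{c_0\}$ be a singleton. For every $j$,
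\begin{equation}\label{e:cells}
|\cC_j|\le(4/s_k)^{2w}\le L^{38wk}.
\end{equation}

Bob receives tables $h_j:\cC_j\to\V$ for $0\le j<k$. Their entries are uniform, mutually independent, and independent of $(G,A,B)\sim\mu$. Starting from $\zeta_0=0$, define for $1\le j\le k$
\begin{equation}\label{e:chain}
v_j=h_{j-1}(c_{j-1}),\qquad\zeta_j=\zeta_{j-1}+\eta^jKv_j,\qquad c_j=\text{the cube in $\cC_j$ containing $\zeta_j$}.
\end{equation}
This is well defined because $|\zeta_j|\le2\eta\sqrt w\le1$. Note that $\zeta_j$ and $c_j$ are functions of $A,B,h_0,\dots,h_{j-1}$.

Call the instance \emph{padded} if, for each $1\le j\le k$, the point $\zeta_j$ is at distance at least $2s_j/L$ from the boundary of $c_j$. If the grids are shifted independently and uniformly, then $\zeta_j$ is independent of the $j$th shift. The instance then fails to be padded with probability at most $k\cdot2w\cdot4/L$. We fix shifts for which
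\begin{equation}\label{e:padded}
\Pr(\text{the instance is not padded})\le8kw/L .
\end{equation}

The next lemma says that a step of the chain multiplies a vector by $G$. It does not require padding.

\begin{lem}\label{l:decode}
Let $c_j'\in\cC_j$ be the cube containing $\zeta_{j-1}$. From $c_j$ and $c_j'$ alone, one can compute a vector within distance $L^{-3}$ of $Gv_j$.
\end{lem}

\begin{proof}
The vector $(m_{c_j}-m_{c_j'})/\eta^j$ is within $\sqrt{2w}\,L^{-7}$ of $Kv_j$. Multiply its last $w$ coordinates by $L^3$. By Lemma~\ref{l:K}, the result is within $(\sqrt{2w}+2\sqrt w)L^{-4}\le L^{-3}$ of $Gv_j$.
\end{proof}

\paragraph{Writing the tables into a convex function.}
Take a $C^2$ function $\chi_1:\R\to[0,1]$ that equals $1$ on $[-\frac12+\frac1L,\frac12-\frac1L]$, vanishes outside $(-\frac12,\frac12)$, and satisfies $|\chi_1'|\le10L$ and $|\chi_1''|\le100L^2$. For $a\in\R^{2w}$, put $\chi(a)=\prod_i\chi_1(a_i)$. Define $\psi_0(\zeta)=\eta\ip{(h_0(c_0),0)}\zeta$ and
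\[
\psi_j(\zeta)=\eta^{j+1}\sum_{c\in\cC_j}\chi\Bigl(\frac{\zeta-m_c}{s_j}\Bigr)\,\ip{(h_j(c),0)}{\zeta-m_c},\qquad1\le j<k .
\]
The inputs of Alice and Bob are
\begin{equation}\label{e:functions}
f_1(x)=\frac\tau2|y-Az|^2,\qquad f_2(x)=\tau^4\phi(Jx),\qquad\text{where }\phi(\zeta)=\frac{|\zeta|^2}2-\sum_{j=0}^{k-1}\psi_j(\zeta).
\end{equation}
Thus $f_1$ depends only on $A$, and $f_2$ depends only on $B$ and the tables.

\begin{lem}\label{l:convex}
The functions $f_1$ and $f_2$ are convex and $1$-Lipschitz on $\X$, for every $p$. If the instance is padded, then every $\eps$-minimizer $\hat x$ satisfies $J\hat x\in c_k$.
\end{lem}

\begin{proof}
We have $|\nabla\chi|\le10L\sqrt{2w}$ and $\norm{\nabla^2\chi}\le200wL^2$. Each summand of $\psi_j$ vanishes outside its own cube, so the product rule gives
\[
|\nabla\psi_j|\le\eta^{j+1}L^2\le1/L,\qquad\norm{\nabla^2\psi_j}\le\eta^{j+1}L^3/s_j=1/L .
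\]
The linear function $\psi_0$ also has gradient of norm at most $1/L$. As $k\le L/2$, the function $\phi$ is $\frac12$-strongly convex, and both $f_1$ and $f_2$ are convex. On $\X$ we have $|x|\le\sqrt d$, and $\norm J\le1/\tau$. Hence both gradients have Euclidean norm at most $\tau L^3\le1/\sqrt d$. This gives the Lipschitz bound for every $p$.

Now suppose the instance is padded. Put $u=\sum_{j=1}^k\eta^jv_j$ and $x^*=x(u)$. Then $Jx^*=\zeta_k$, and $x^*\in\X$ by Lemma~\ref{l:K}. For $1\le j<k$ we have $|\zeta_k-\zeta_j|\le2\eta^{j+1}\sqrt w<s_j/L$. So the cutoff of the cube $c_j$ equals $1$ near $\zeta_k$, and
\[
\sum_{j=0}^{k-1}\nabla\psi_j(\zeta_k)=\sum_{j=0}^{k-1}\eta^{j+1}(v_{j+1},0)=(u,0).
\]
The gradient of $f_1+f_2$ at $x^*$ is thus $\tau^4$ times that of $f_0(x)-\ip uz$, which is zero. By strong convexity of $\phi$,
\[
(f_1+f_2)(\hat x)-(f_1+f_2)(x^*)\ge\tau^4|J\hat x-\zeta_k|^2/4 .
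\]
Since $\eps=\tau^8$, an $\eps$-minimizer satisfies $|J\hat x-\zeta_k|\le2\tau^2\le2L^{-20k}<2s_k/L$. Hence $J\hat x\in c_k$.
\end{proof}

\section{Proof of the Lower Bound in Theorem~\ref{t:main}}\label{s:lower}

Put $\delta=\lfloor w\lambda/5\rfloor$. We show that each step of the chain costs $\delta$ qubits.

\begin{thm}\label{t:chain}
Suppose Alice receives $A$, and Bob receives $B$ and the tables, distributed as in Section~\ref{s:functions}. A quantum protocol of cost at most $k\delta$ outputs $c_k$ with probability at most $(d\lambda)^{-2}$.
\end{thm}

Fix such a protocol and divide it into $k$ phases of cost at most $\delta$ each. We let Bob hold the tables in quantum registers, initialized in the uniform superposition and used only as controls. This does not change the joint distribution of the tables and the output.

Let $\Psi_j=\Psi_j(A,B)$ be the joint pure state after phase $j$. Let $U_j$ be the unitary of that phase, so that $\Psi_j=U_j\Psi_{j-1}$. For vectors that depend on $(A,B)$, we use the averaged inner product $\ip\Phi{\Phi'}_\mu=\E_\mu\ip{\Phi(A,B)}{\Phi'(A,B)}$ and the associated norm $\norm\cdot_\mu$.

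An \emph{operator of level $j$} acts on the registers that Bob holds after phase $j$, may depend on $B$, and is block diagonal with respect to the values of $h_0,\dots,h_{j-1}$. Given such operators $(O_c)_{c\in\cC_j}$, we write $O_{c_j}$ for the operator that acts on each block as $O_c$ with $c=c_j(A,B,h_0,\dots,h_{j-1})$.

\begin{defn}[Fresh entries]
A \emph{freshness projector} for the entry $h_j(c)$ is an operator of level $j$ that on each block has the form $WW^\dagger$, where
\[
W=|\V|^{-1/2}\sum_{v\in\V}\ket v\otimes W_v .
\]
Here $\ket v$ is a state of the register holding $h_j(c)$, and each $W_v$ is a unitary on Bob's remaining registers in the block.
\end{defn}

The map $W$ is an isometry, so $WW^\dagger$ is an orthogonal projection. In a state in its range, the entry behaves like a uniformly random input that Bob has only just received. We first show that almost all entries are fresh.

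\begin{lem}\label{l:fresh}
For each $0\le j<k$ there are freshness projectors $(P_c)_{c\in\cC_j}$ for the entries of $h_j$ such that
\[
\sum_{c\in\cC_j}\norm{(I-P_c)\Psi_j}_\mu^2\le6j\delta .
\]
\end{lem}

\begin{proof}
Fix $B$ and $h_0,\dots,h_{j-1}$. Give Alice her input in the superposition $\sum_A\sqrt{\mu(A\mid B)}\ket A$, used only as a control. Let $\Omega$ be the resulting pure state after phase $j$, and let $\mathsf R$ denote all of Alice's registers. Put $I_c=I(h_j(c);\mathsf R)$, with the table measured. By (F2), $\sum_cI_c\le2j\delta$.

Fix $c$ and write $\Omega=|\V|^{-1/2}\sum_v\ket v\otimes\Omega_v$, where the first factor holds $h_j(c)$. Each $\Omega_v$ is a unit vector. Let $\rho_v$ be its marginal on $\mathsf R$, and let $\rho$ be the average of the $\rho_v$. Then $I_c=\E_vD(\rho_v\|\rho)$. By (F3), for independent uniform $v,v'$,
\[
\E_{v,v'}\bigl[1-F(\rho_v,\rho_{v'})\bigr]\le4\,\E_v\bigl[1-F(\rho_v,\rho)\bigr]\le\tfrac32I_c .
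\]
Choose $v'$ such that $\bar F:=\E_vF(\rho_v,\rho_{v'})\ge1-\frac32I_c$. By Uhlmann's theorem, there are unitaries $W_v$ on Bob's remaining registers with $\ip{\Omega_v}{W_v\Omega_{v'}}=F(\rho_v,\rho_{v'})$. They define $W$ and $P_c=WW^\dagger$ on this block. The unit vector $W\Omega_{v'}$ lies in the range of $P_c$ and has inner product $\bar F$ with $\Omega$. Therefore
\[
\norm{(I-P_c)\Omega}^2\le1-\bar F^2\le3I_c .
\]
The operator $P_c$ does not act on the register $\ket A$, so the left side is the average over $A\sim\mu(\cdot\mid B)$ of the same quantity for fixed $A$. Summing over $c$ and averaging over $B,h_0,\dots,h_{j-1}$ proves the lemma.
\end{proof}

Next we show that if the entry selected by the chain is fresh, one more phase is not enough to find the following address.

\begin{lem}\label{l:rewind}
Let $1\le j\le k$, let $(P_c)_{c\in\cC_{j-1}}$ be freshness projectors for the entries of $h_{j-1}$, and put $\Phi=U_jP_{c_{j-1}}\Psi_{j-1}$. If $(E_c)_{c\in\cC_j}$ are positive semidefinite operators of level $j$ with $\sum_cE_c\preceq I$, then
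\[
\ip\Phi{E_{c_j}\Phi}_\mu\le2L^{-1/8}.
\]
\end{lem}

\begin{proof}
All operators involved are block diagonal with respect to $h_0,\dots,h_{j-2}$. It suffices to prove the bound for each fixed value of these tables. Let $\beta$ denote the corresponding left side.

Now $c_{j-1}$, $\zeta_{j-1}$ and the cube $c_j'$ of Lemma~\ref{l:decode} are functions of $(A,B)$. For $v\in\V$, let $c(v)\in\cC_j$ be the cube containing $\zeta_{j-1}+\eta^jKv$. Thus $c_j=c(v)$ when $h_{j-1}(c_{j-1})=v$.

\paragraph{A moment inequality.}
Fix $(A,B)$. Write $P_{c_{j-1}}=WW^\dagger$ and put $\Xi=W^\dagger\Psi_{j-1}$, so that $\norm\Xi\le1$. Both $U_j$ and the $E_c$ are block diagonal with respect to the value $v$ of $h_{j-1}(c_{j-1})$. Denote their blocks by $U^v$ and $E_c^v$, and set
\[
O_v=(U^vW_v)^\dagger\,E^v_{c(v)}\,(U^vW_v),\qquad\bar O=\E_vO_v .
\]
Since $\Phi=|\V|^{-1/2}\sum_v\ket v\otimes U^vW_v\Xi$, we have $\beta=\E_\mu\ip\Xi{\bar O\Xi}$.

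Let $m=2w$, and let $u_1,\dots,u_m$ be independent and uniform on $\V$. The operator $\bar O$ is positive semidefinite and $\norm\Xi\le1$, so Jensen's inequality gives
\[
\ip\Xi{\bar O\Xi}^m\le\ip\Xi{\bar O^m\Xi}=\E_u\ip\Xi{O_{u_m}\cdots O_{u_1}\Xi}\le\E_u\norm{O_{u_m}\cdots O_{u_1}\Xi}.
\]
Squaring, averaging over $(A,B)$, and using Jensen's inequality again, we obtain
\begin{equation}\label{e:moment}
\beta^{2m}\le\E_\mu\E_u\norm{O_{u_m}\cdots O_{u_1}\Xi}^2 .
\end{equation}

\paragraph{A protocol for learning $G$.}
Alice receives $A$ and Bob receives $B$, and they proceed as follows.
\begin{enumerate}
\item Bob guesses the pair $(c_{j-1},c_j')$ uniformly at random. He uses the guess to define his operations below.
\item Bob prepares $h_{j-1},\dots,h_{k-1}$ in uniform superposition, and the parties run the first $j-1$ phases. Bob then performs a measurement that has $W^\dagger$ as one of its Kraus operators.
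\item For $i=1,\dots,m$, Bob samples $u_i$ and applies $W_{u_i}$. They run phase $j$ with the selected entry set to $u_i$, which implements $U^{u_i}$. Bob performs a measurement whose Kraus operators include $(E_c^{u_i})_{c\in\cC_j}$, and records the outcome. They then run phase $j$ backwards, and Bob applies $W_{u_i}^\dagger$.
\end{enumerate}
The measurement in step 3 exists because $\sum_c(E_c^v)^2\preceq\sum_cE_c^v\preceq I$. Alice needs to know neither the guess nor the $u_i$. The cost is at most $(k+2m)\delta\le5w\delta\le w^2\lambda$.

By~\eqref{e:cells}, the guess is correct with probability at least $L^{-76wk}\ge L^{-w^2/10}$, independently of $(G,A,B)$. Condition on a correct guess. The right side of~\eqref{e:moment} is then exactly the probability that step 2 applies $W^\dagger$ and the recorded outcomes are $c(u_1),\dots,c(u_m)$. In that event, Lemma~\ref{l:decode} gives Bob a matrix $Y$ with $\norm{Y-GV}\le\sqrt m\,L^{-3}$, where $V\in\R^{w\times m}$ has columns $u_i$. If $\sigma_w(V)\ge1/L$, then
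\[
\norm{YV^\top(VV^\top)^{-1}-G}\le\sqrt m\,L^{-2}<\frac1{2L},
\]
and Bob recovers $G$ by rounding.

It remains to bound the probability that $\sigma_w(V)<1/L$. A unit vector $a\in\R^w$ has a coordinate of magnitude at least $w^{-1/2}$, so $\Pr(|\ip a{u_i}|\le2/L)\le5\sqrt w/L$. Take a $1/(2wL)$-net of the unit sphere, of size at most $(6wL)^w$. Since $\norm V\le2w$, the event $\sigma_w(V)<1/L$ implies $|V^\top a|\le2/L$ for some $a$ in the net. Hence
\[
\Pr\bigl(\sigma_w(V)<1/L\bigr)\le(6wL)^w\bigl(5\sqrt w/L\bigr)^{2w}=(150w^2/L)^w\le L^{-w/2}.
\]

Lemma~\ref{l:mask} now yields $L^{-w^2/10}\bigl(\beta^{4w}-L^{-w/2}\bigr)\le L^{-w^2/5}$. Thus $\beta^{4w}\le2L^{-w/2}$, and $\beta\le2L^{-1/8}$.
\end{proof}

The two lemmas feed each other. Few entries fail to be fresh, and Bob can search for them by a measurement. If the entry selected by the chain were among them, this measurement would guess its address.

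\begin{proof}[Proof of Theorem~\ref{t:chain}]
Put $\Lambda=d\lambda$, so that $2L^{-1/8}\le\Lambda^{-12}$ and $6k\delta\le\Lambda^2$. For each $j<k$, take the projectors of Lemma~\ref{l:fresh} and define
\[
\xi_j=\norm{(I-P_{c_j})\Psi_j}_\mu,\qquad\Phi_{j+1}=U_{j+1}P_{c_j}\Psi_j .
\]
Then $\xi_0=0$ and $\norm{\Psi_{j+1}-\Phi_{j+1}}_\mu=\xi_j$.

Let $1\le j<k$, and write $Z_c=I-P_c$ for $c\in\cC_j$. Let $\Pi$ be the spectral projector of $\sum_cZ_c$ for the interval $[0,\Lambda^7]$. By Lemma~\ref{l:fresh} and Markov's inequality,
\[
\norm{(I-\Pi)\Psi_j}_\mu^2\le6j\delta\,\Lambda^{-7}\le\Lambda^{-5}.
\]
The operators $E_c=\Lambda^{-7}\,\Pi Z_c\Pi$ are positive semidefinite, have level $j$, and sum to at most $I$. By Lemma~\ref{l:rewind},
\[
\norm{Z_{c_j}\Pi\Phi_j}_\mu^2=\Lambda^7\ip{\Phi_j}{E_{c_j}\Phi_j}_\mu\le\Lambda^{-5}.
\]
Since $Z_{c_j}$ and $\Pi$ are contractions,
\[
\xi_j=\norm{Z_{c_j}\Psi_j}_\mu\le\norm{Z_{c_j}\Pi\Phi_j}_\mu+\norm{\Psi_j-\Phi_j}_\mu+\norm{(I-\Pi)\Psi_j}_\mu\le\xi_{j-1}+2\Lambda^{-5/2}.
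\]
It follows that $\xi_{k-1}\le2k\Lambda^{-5/2}$.

Finally, let $(E_c)_{c\in\cC_k}$ describe Bob's output measurement. These operators have level $k$. By Lemma~\ref{l:rewind}, the square root of the success probability is
\[
\norm{E_{c_k}^{1/2}\Psi_k}_\mu\le\norm{E_{c_k}^{1/2}\Phi_k}_\mu+\xi_{k-1}\le\Lambda^{-6}+2k\Lambda^{-5/2}\le\Lambda^{-1}.\qedhere
\]
\end{proof}

\paragraph{Completing the proof of Theorem~\ref{t:main}.}
Run an optimization protocol of cost at most $k\delta$ on the functions~\eqref{e:functions}, and let Bob report the cube of the $k$th grid containing $J\hat x$. By Lemma~\ref{l:convex}, inequality~\eqref{e:padded} and Theorem~\ref{t:chain}, the protocol finds an $\eps$-minimizer with probability at most $(d\lambda)^{-2}+8kw/L<2/3$. Hence $Q^*(\eps,p)>k\delta$.

We have $\log L=O(\log d)$ if $\lambda\le d^2$, and $\lambda/\log L=\Omega(d)$ otherwise. So for all $d\ge2$ and $\eps\le1/10$,
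\begin{equation}\label{e:compare}
\min\{d,\lambda/\log L\}=\Omega\bigl(\min\{d,\lambda/\log d\}\bigr).
\end{equation}
When $k\ge1$, we have $k=\Omega(\min\{d,\lambda/\log L\})$ and $\delta=\Omega(d\lambda)$, which gives the claimed bound.

If $k=0$, then $\min\{d,\lambda/\log d\}=O(1)$ by~\eqref{e:compare}, and it suffices to show $Q^*(\eps,p)=\Omega(d\lambda)$. Take $f_2=0$ and $f_1(x)=\norm{x-a}_p$, where $a$ is uniform on a $3\eps$-separated subset of $\X$ of size at least $(3\eps)^{-d}$. An $\eps$-minimizer determines $a$. By (F2) and Fano's inequality,
\[
2Q^*(\eps,p)\ge\tfrac23\,d\log\frac1{3\eps}-1\ge\frac{d\lambda}6 .
\]
This completes the proof.\qed

\section{Comments on Moderate Accuracy and the Remaining Gap}

For $\eps\le d^{-d}$, the only gap left in Theorem~\ref{t:main} is the factor $\log d$. In the upper bound, it comes from describing each cut to precision about $1/d$.

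For larger $\eps$ we do not determine $Q^*(\eps,p)$. In particular, for $\eps=1/\mathrm{poly}(d)$ our lower bound has the same order as the length of the answer. Keeping Bob's function convex forces each table to sit at a scale $\mathrm{poly}(d\lambda)$ times finer than the previous one, so at most $O(\lambda/\log d)$ tables fit. Whether quantum protocols need nearly $d^2$ qubits at inverse polynomial accuracy is a question that our method leaves open. So is the case of two quadratic functions, since our tables make $f_2$ nonquadratic.

\end{document}
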